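\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,xspace,tikz,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\cc}[1]{\ensuremath{\mathsf{#1}}\xspace}
\newcommand{\TFNP}{\cc{TFNP}}
\newcommand{\PPAD}{\cc{PPAD}}
\newcommand{\PPADS}{\cc{PPADS}}
\newcommand{\PPP}{\cc{PPP}}
\newcommand{\PWPP}{\cc{PWPP}}
\newcommand{\PPA}{\cc{PPA}}
\newcommand{\PLS}{\cc{PLS}}
\newcommand{\EOL}{\textsc{EndOfLine}\xspace}
\newcommand{\SOL}{\textsc{SinkOfLine}\xspace}
\newcommand{\RC}{\textsc{RowColumn}\xspace}
\newcommand{\BC}{\textsc{BoxCollision}\xspace}
\newcommand{\ZS}{\textsc{ZeroSum}\xspace}
\newcommand{\Mink}{\textsc{Minkowski}\xspace}
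\newcommand{\ES}{\textsc{EqualSums}\xspace}
\newcommand{\Dir}{\textsc{Dirichlet}\xspace}
\newcommand{\SIS}{\textup{SIS}\xspace}
\newcommand{\SIVP}{\textup{SIVP}\xspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{\huge Short Vectors at the End of a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The existence of short lattice vectors is usually proved with the pigeonhole
principle. We show that such vectors can also be found by following a line in an
exponentially large directed graph.

Our first result is that \Mink, \ES, \Dir, and the Short Integer Solution
problem (\SIS) all lie in \PPADS, right up to the pigeonhole threshold. So none
of them is \PPP-complete unless $\PPP=\PPADS$. Provided that these classes
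differ, this answers a question of Papadimitriou from 1994 and refutes a
conjecture of Ban, Jain, Papadimitriou, Psomas, and Rubinstein.

Our second result is that \SIS with $n$ rows, a prime power modulus $q$, and
$8qn\lceil\log_2 q\rceil$ columns reduces to \PPAD in randomized polynomial
time. Hence finding a Nash equilibrium is at least as hard as approximating the
shortest independent vectors problem within a factor $n^{3/2+\eps}$ in the worst
case, and \PPAD is hard on average unless that problem can be solved in
randomized polynomial time. The earlier lattice-based hardness results for \PPAD
that we know of need subexponential hardness or a second assumption.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

\textbf{Lines and pigeons.}
Search problems that always have an efficiently checkable solution form the
class \TFNP. Its subclasses are distinguished by the argument that guarantees
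the solution~\cite{Pap94}. In \PPAD we are given the start of a line in a graph
that consists of directed lines and cycles, and we must find any other endpoint.
This class captures the complexity of Nash equilibria~\cite{DGP09,CDT09}. In
\PPADS the endpoint must be a sink. In \PPP we must find a collision of a
function whose domain is larger than its range, and in \PWPP the domain is at
least twice as large as the range. We have
$\PPAD\subseteq\PPADS\subseteq\PPP$, and both inclusions are strict relative to
an oracle~\cite{BCEIP98}. Intuitively, \PPADS is the pigeonhole principle for
functions that we know how to invert.

\head{Short vectors.}
The best-known problems in \PPP ask for a short integer solution to a linear
system. In \ES we are given $m$ positive integers whose total is less than
$2^m-1$, and we seek two subsets with the same sum. Papadimitriou asked whether
this problem is \PPP-complete when he introduced the class~\cite{Pap94}. Ban et
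al.~\cite{BJPPR19} reduced it, along with the problem \Dir of simultaneous
Diophantine approximation, to the problem \Mink of finding the lattice vector
promised by Minkowski's theorem. They conjectured that \Mink is \PPP-complete.
Sotiraki, Zampetakis, and Zirdelis~\cite{SZZ18} proved that two generalizations,
\textsc{Blichfeldt} and constrained \SIS, are indeed \PPP-complete, but the
status of the original problems has remained open. The functions involved are
believed to be one-way~\cite{Ajt96}, which makes \PPADS look like an unlikely
home for them.

\head{Our contribution.}
Our starting point is that a function need not be inverted in the standard
basis. For a linear function, the Fourier transform of the set of pigeons can be
evaluated efficiently, and this is enough to build a line. To make this precise
we introduce the problem \RC, which expresses the fact that a matrix has the
same total whether it is summed by rows or by columns, and we show that it is
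\PPADS-complete. We then prove two main results.

\begin{itemize}[leftmargin=*]
\item \Mink, \ES, \Dir, and \SIS are in \PPADS (Theorem~\ref{thm:ppads}). The
reductions are deterministic, and they work as soon as there is one more pigeon
than there are holes. So if any of these problems is \PPP-hard, even under
Turing reductions, then $\PPP=\PPADS$. A negative answer has to be conditional,
since every problem in \PPP would be complete if the whole class were solvable
in polynomial time.

\item When $q$ is a prime power and there are at least $8qn\lceil\log_2q\rceil$
columns, \SIS reduces to \PPAD in randomized polynomial time
(Theorem~\ref{thm:sis}). These parameters are covered by known worst-case to
average-case reductions. As a consequence, \PPAD is hard on average if the
shortest independent vectors problem (\SIVP) is hard to approximate within
$n^{3/2+\eps}$ in the worst case (Corollary~\ref{cor:sivp}). Only polynomial
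hardness is needed.
\end{itemize}
Figure~\ref{fig:map} shows how the reductions fit together.

\begin{figure}[t]
\centering
\begin{tikzpicture}[>=stealth,font=\small,
  cl/.style={draw,rounded corners}]
\node[cl] (ppp) at (0,4.8) {\PPP};
\node[cl] (ppads) at (0,3.6) {\PPADS};
\node[cl] (ppad) at (4.5,3.6) {\PPAD};
\node (nash) at (7.2,3.6) {Nash};
\node (rc) at (0,2.4) {\RC};
\node (bc) at (0,1.2) {\BC};
\node (four) at (-1,0) {\Mink, \ES, \Dir, \SIS};
\node (zs) at (4.5,2.4) {\ZS};
\node (sis) at (4.5,1.2) {\SIS, $m\ge 8qn\lceil\log_2q\rceil$};
\node (sivp) at (4.5,0) {$n^{3/2+\eps}$-\SIVP};
\draw[->] (ppads)--(ppp);
\draw[->] (ppad)--(ppads);
\draw[<->] (ppad)--(nash);
\draw[<->] (rc)--node[right]{$*$}(ppads);
\draw[->] (bc)--node[right]{$*$}(rc);
\draw[->] (four)--(bc);
\draw[->] (zs)--node[right]{$*$}(ppad);
\draw[->,dashed] (sis)--node[right]{$*$}(zs);
\draw[->,dashed] (sivp)--node[right]{\cite{MP13}}(sis);
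\end{tikzpicture}
\caption{Reductions and inclusions. Dashed arrows are randomized reductions, and
a star marks a new result.}
\label{fig:map}
\end{figure}

\head{Related work.}
Hardness of \PPAD was first derived from indistinguishability
obfuscation~\cite{BPR15,GPS16}, and then from the soundness of the Fiat--Shamir
transform~\cite{CHK19}. The latter approach led to hardness from subexponential
Learning with Errors (LWE)~\cite{JKKZ21} and from subexponential decisional
Diffie--Hellman~\cite{KLV23}. Polynomially hard LWE suffices when it is combined
with the hardness of iterated squaring~\cite{BCH22}, or with an average-case
assumption about space-bounded computation~\cite{CFJW25}. The work closest to
our second result is that of Choudhuri~\cite{Cho26}, who obtained \PPAD hardness
from \SIS. In the form quoted in~\cite{BFHS26}, that result assumes hardness of
\SIS with a quasi-polynomial norm bound together with exponential hardness of a
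planted search problem. All of these works build a line whose vertices can be
verified, and so they also give hardness for $\PPAD\cap\PLS$~\cite{HY20}, which
our reduction does not. Fleming et al.~\cite{FGG26} recently used a signed
counting argument to show that \PPAD is hard in the random oracle model, and
asked whether the oracle can be replaced by a well-studied assumption.

For \ES and \Mink we know of no earlier containment in a class below \PPP, apart
from the containment of their weak versions in \PWPP. See~\cite{CDSW26} for a
recent account, including algorithms. Systems modulo $q$ with about $qn$ columns
have short solutions by a theorem of Olson~\cite{Ols69}. The corresponding
search problems were placed in \PPA and its modular analogues by
Varga~\cite{Var14} and by G\"o\"os et al.~\cite{GKSZ20}. Those classes contain
\PPAD, and the arguments do not orient the line.

Our reductions draw on several classical ideas. The sum of squares in
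Section~\ref{sec:mink} is a finite form of Siegel's proof of Minkowski's
theorem~\cite{Sie35}. Matching the incoming arcs of a node with its outgoing
arcs goes back to~\cite{Pap94}, and the view of \PPAD and \PPADS as counting with
identities and inequalities is developed in~\cite{GHJ24}. In
Section~\ref{sec:sis}, making a product vanish at every character is the method
of van Emde Boas and Kruyswijk~\cite{EBK69} (see also~\cite{AGP94,NP21}), the
binomial coefficients come from polynomial proofs of Olson's
theorem~\cite{AFK84,Var14}, and alternating between involutions is the principle
of Garsia and Milne~\cite{GM81}.

\section{\RC}
\label{sec:rc}

We begin with the problems that define \PPAD and \PPADS. We write $[n]$ for
$\{1,\dots,n\}$, and $\mathbf 1[E]$ for the indicator of a condition $E$.

\begin{definition}[\EOL and \SOL~\cite{Pap94,BCEIP98}]
The input is a pair of circuits $S,P:\{0,1\}^\ell\to\{0,1\}^\ell$ with
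$P(0^\ell)=0^\ell\ne S(0^\ell)$. A solution of \EOL is one of the following.
\begin{enumerate}[label=(E\arabic*)]
\item A string $v$ with $P(S(v))\ne v$.
\item A string $v\neq 0^\ell$ with $S(P(v))\ne v$.
\end{enumerate}
In \SOL only solutions of type (E1) are allowed.
\end{definition}

The classes \PPAD and \PPADS consist of the problems that reduce in polynomial
time to \EOL and \SOL, respectively. We will describe graphs rather than
circuits, which is justified as follows.

\begin{observation}
\label{obs:graph}
Consider a loop-free directed graph on a set of $\ell$-bit strings, with all
in-degrees and out-degrees at most one, and with a known start vertex that has a
successor but no predecessor. Suppose that we can recognize vertices, and find
successors and predecessors, in polynomial time. Then in polynomial time we can
build circuits whose (E1) solutions are vertices without a successor, and whose
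(E2) solutions are vertices other than the start without a predecessor.
\end{observation}

To see this, rename the start vertex $0^\ell$, and let $S$ and $P$ return their
argument whenever the required neighbour does not exist.

Our new problem concerns an exponentially large matrix, presented by the prefix
sums of its rows and of its columns.

\begin{definition}[\RC]
The input consists of positive integers $I,J$ in binary, and circuits that
compute integers $R(i,j)$ and $C(i,j)$ for $(i,j)\in[I]\times[J]$, such that
$C(I,1)>0$. We set $R(i,0)=C(0,j)=0$. A solution is one of the following.
\begin{enumerate}[label=(R\arabic*)]
\item A row $i$ with $R(i,J)>0$.
\item A column $j$ with $C(I,j)<0$.
\item A cell $(i,j)$ with $R(i,j)-R(i,j-1)<C(i,j)-C(i-1,j)$.
\end{enumerate}
\end{definition}

If there is no (R3) solution, then summing over all cells gives
$\sum_iR(i,J)\ge\sum_jC(I,j)$. Since $C(I,1)>0$, there is then a solution of
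type (R1) or (R2).

\head{\RC to \SOL and back.}
We treat the prefix sums as a flow on a grid. Flow enters at the end of each
column, moves along the column, turns into the rows, and leaves at their ends.
Negative values are flows in the opposite direction. Splitting the flow into
units gives a collection of lines, and a line can only stop at a solution. The
converse reduction uses an adjacency matrix. Appendix~\ref{app:rc} gives the
details of both, and proves the following.

\begin{theorem}
\label{thm:rc}
\RC is \PPADS-complete.
\end{theorem}

\head{Real matrices.}
The matrices that we need have irrational entries. Rounding their prefix sums
creates small errors in almost every cell, and each could be a spurious
solution. To avoid this, we move a little mass from the first column into the
others, so that every error has the harmless sign. The next lemma is proved in
Appendix~\ref{app:round}.

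\begin{lemma}
\label{lem:round}
Suppose that each instance of a search problem determines a real $I\times J$
matrix $W$, where $I$ and $J$ can be computed in polynomial time, such that:
\begin{enumerate}
\item any prefix sum of a row or column of $W$ can be approximated to within
$2^{-b}$, deterministically, in time polynomial in $b$ and the size of the
instance;
\item every row sum is an integer, and a row with a positive sum yields a
solution of the instance in polynomial time;
\item every column sum is non-negative, and the first is at least $1$.
\end{enumerate}
Then the problem reduces in polynomial time to \RC.
\end{lemma}

\section{Minkowski's Problem and Equal Sums}
\label{sec:mink}

This section deals with the following four problems. All numbers are in binary.

\begin{definition}[\ES, \Mink, \Dir, and \SIS]
\leavevmode
\begin{itemize}[leftmargin=*]
\item \ES: given positive integers $a_1,\dots,a_m$ with $\sum_ja_j<2^m-1$, find
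two distinct subsets of $[m]$ that give the same sum.
\item \Mink: given $B\in\mathbb Q^{n\times n}$, find a non-zero $z\in\Z^n$ with
$\|Bz\|_\infty\le|\det B|^{1/n}$.
\item \Dir: given rationals $\alpha_1,\dots,\alpha_n$ and an integer $N\ge1$,
find integers $1\le d\le N^n$ and $p_1,\dots,p_n$ with $|d\alpha_i-p_i|<1/N$ for
all $i$.
\item \SIS: given $A\in\Z_q^{n\times m}$ and an integer $\beta\ge 1$ with
$(\beta+1)^m>q^n$, find a non-zero $z\in\Z^m$ with $Az\equiv0\pmod q$ and
$\|z\|_\infty\le\beta$.
\end{itemize}
\end{definition}

A solution of \Mink also satisfies $\|Bz\|_p\le n^{1/p}|\det B|^{1/n}$, so the
$\ell_p$ versions of the problem are covered too. By standard arguments, given
in Appendix~\ref{app:four}, all four problems reduce to the next one.

\begin{definition}[\BC]
The input is a group $G=\Z_{q_1}\times\dots\times\Z_{q_k}$, elements
$a_1,\dots,a_m\in G$, and a box $X=\prod_{j=1}^m\{0,\dots,b_j-1\}$ with
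$|X|>|G|$. Writing $h(x)=\sum_jx_ja_j$, we must find distinct $x,y\in X$ with
$h(x)=h(y)$.
\end{definition}

\head{Overview of \BC to \RC.}
Let $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$, and for $t,g\in G$ let
$\chi_t(g)=e(\sum_lt_lg_l/q_l)$. We use a matrix with a row for each pair
$(x,y)\in X\times X$, a column for each $t\in G$, and entries
\begin{equation}
\label{eq:W}
W\big((x,y),t\big)=\operatorname{Re}\chi_t\big(h(x)-h(y)\big)
-|G|\cdot\mathbf 1[x=y]\cdot\mathbf 1[t=0].
\end{equation}
By orthogonality of characters, a row sums to $|G|$ if it is a collision, and to
zero otherwise. A column $t\ne0$ sums to $|\sum_x\chi_t(h(x))|^2$, which is
non-negative. The column $t=0$ sums to $|X|(|X|-|G|)$, which is positive because
there are more pigeons than holes.

For example, take $G=\Z_3$, $a_1=1$, $a_2=2$, and $X=\{0,1\}^2$. The column sums
are $4$, $1$, and $1$. Their total is accounted for by the two rows $(00,11)$
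and $(11,00)$, each of which sums to $3$.

So far we have used nothing about $h$. Its linearity is needed only to compute
prefix sums. An initial segment of a box is a union of a few smaller boxes, and
the sum of a character over a box is a product of geometric series. This step is
not available for the \PPP-complete problems of~\cite{SZZ18}, where the set of
pigeons can encode an arbitrary circuit. The full reduction appears in
Appendix~\ref{app:mink}, and it gives our first main result.

\begin{theorem}
\label{thm:ppads}
\BC is in \PPADS, and hence so are \ES, \Mink, \Dir, and \SIS.
\end{theorem}

Buss and Johnson showed that \PPADS is closed under polynomial-time Turing
reductions~\cite{BJ12}. Since $\PPADS\subseteq\PPP$, we obtain the following.

\begin{corollary}
If any of \ES, \Mink, \Dir, or \SIS is \PPP-hard under polynomial-time Turing
reductions, then $\PPP=\PPADS$. If any of them is \PWPP-hard, then
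$\PWPP\subseteq\PPADS$.
\end{corollary}

\section{The Short Integer Solution Problem}
\label{sec:sis}

The graph built in Section~\ref{sec:mink} has many sources that are easy to
find, because the columns with $t\neq0$ have non-negative sums rather than sums
equal to zero. To reach \PPAD we need exact cancellation. We achieve this for
the following problem. We write $a_1,\dots,a_m$ for the columns of $A$, and
$\ip{t}{g}=\sum_it_ig_i \bmod q$.

\begin{definition}[\ZS]
The input is a prime power $q=p^k$ and a matrix $A\in\Z_q^{n\times m}$ with
$m>n(q-1)$. A solution is one of the following.
\begin{enumerate}[label=(Z\arabic*)]
\item A non-zero $x\in\{0,1\}^m$ with $Ax\equiv0\pmod q$.
\item A vector $t\in\Z_q^n$ with $\ip{t}{a_j}\ne0$ for all $j\in[m]$.
\end{enumerate}
\end{definition}

Note that $q\le m$, so $q$ is at most the size of the input.

\head{Overview of \ZS to \EOL.}
Suppose that there were no solutions, and let $|x|$ be the number of ones in
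$x$. We derive two false identities, each by pairing positive terms with
negative terms. The first comes from the characters of $\Z_q^n$:
\[
q^n=q^n\sum_{x:\,Ax\equiv0}(-1)^{|x|}
=\sum_{t\in\Z_q^n}\prod_{j=1}^m\big(1-e(\ip{t}{a_j}/q)\big)=0 .
\]
Here the first equality uses the absence of (Z1) solutions, and the last uses
the absence of (Z2) solutions. The pairing behind this identity is a graph with
$q^n=p^r$ known sources, where $r=kn$, in which every other endpoint gives a
solution. Polynomially many known sources can be traded for a single
one~\cite{GH21}, but we have exponentially many.

\head{Reducing to one source.}
The second identity comes from Olson's theorem. There is a polynomial $N(x)$ of
degree less than $m$ such that $N(0)=1$, and such that $p$ divides $N(x)$
whenever $Ax\not\equiv 0$. Its alternating sum over $\{0,1\}^m$ vanishes, which
gives $1+p\kappa=0$ for a certain signed count $\kappa$. Now observe that
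\begin{equation}
\label{eq:series}
1=(1+p\kappa)\sum_{i=0}^{r-1}(-p\kappa)^i+p^r(-\kappa)^r .
\end{equation}
Our two pairings cancel the two terms on the right. The term $1$ on the left is
then the only one without a partner, and it becomes the start of the line.

Concretely, a vertex is a word of at most $r$ objects counted by $p\kappa$. Each
object carries one digit in base $p$. The second pairing adds, replaces, or
removes the last object of the word. Once the word has length $r$, its digits
name one of the $p^r$ sources of the first graph, and the line continues inside
that graph. Appendix~\ref{app:sis} gives the construction and proves the
following.

\begin{theorem}
\label{thm:zs}
\ZS is in \PPAD.
\end{theorem}

\head{From \SIS to \ZS.}
It remains to rule out solutions of type (Z2). We do this by replacing the
columns of $A$ with the differences of disjoint random pairs of columns. Each
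fixed $t$ is orthogonal to such a difference with probability at least $1/(2q)$,
so $O(qn\log q)$ pairs deal with every $t$. The details are in
Appendix~\ref{app:pairs}.

\begin{theorem}
\label{thm:sis}
Let $q$ be a prime power and let $m\ge8qn\lceil\log_2q\rceil$. There is a
randomized polynomial-time algorithm that maps any $A\in\Z_q^{n\times m}$ to an
instance of \EOL such that, with probability at least $1-q^{-n}$, every solution
of that instance yields in polynomial time a non-zero $z\in\{-1,0,1\}^m$ with
$Az\equiv0\pmod q$.
\end{theorem}

\head{Worst-case lattice problems.}
In $\gamma$-\SIVP we are given a basis of an $n$-dimensional lattice, and we
must find $n$ linearly independent lattice vectors whose maximum Euclidean
length is within a factor $\gamma$ of the smallest possible. We use the
following special case of a theorem of Micciancio and Peikert, which sharpens
the reductions of~\cite{Ajt96,GPV08}.

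\begin{theorem}[\cite{MP13}]
\label{thm:mp}
Let $\delta>0$ be a constant, let $m,q\le\poly(n)$, and let $L\ge1$ satisfy
$q\ge L\cdot n^\delta$. Suppose that a randomized polynomial-time algorithm,
given a uniformly random $A\in\Z_q^{n\times m}$, finds a non-zero
$z\in\{-1,0,1\}^m$ with $Az\equiv0\pmod q$ and $\|z\|_2\le L$, with probability
at least $1/\poly(n)$. Then $\gamma$-\SIVP can be solved on all $n$-dimensional
lattices in randomized polynomial time, for some $\gamma=\tilde O(L\sqrt n)$.
\end{theorem}

Although we have more than $q$ columns, our solutions have length at most
$\sqrt m$, and this is smaller than $q$ by a polynomial factor once
$q\ge n^{1+\eps}$. So, as we verify in Appendix~\ref{app:pairs}, the two theorems
can be combined.

\begin{corollary}
\label{cor:sivp}
For every constant $\eps>0$ there are polynomial-time samplable distributions
$\mathcal D_n$ over instances of \EOL with the following property. If a
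randomized polynomial-time algorithm solves instances from $\mathcal D_n$ with
probability at least $1/\poly(n)$, then $n^{3/2+\eps}$-\SIVP can be solved in
randomized polynomial time in the worst case. In particular, the same conclusion
holds if a Nash equilibrium of a two-player game can be found in polynomial time.
\end{corollary}

\section{Open Problems}

We have not determined the exact complexity of \Mink or \ES. They might be
\PPADS-complete, or they might lie in \PPAD. Our method would need a new way to
cancel the non-negative columns of~\eqref{eq:W} in order to show the latter.

Randomness enters Theorem~\ref{thm:sis} only through the choice of pairs, and we
expect that it can be removed.

\begin{conjecture}
There is a constant $c$ such that \SIS with $\beta=1$, a prime power modulus
$q$, and $m\ge(qn)^c$ is in \PPAD.
\end{conjecture}

Finally, our lines come with no potential function that increases along them.
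Does \SIVP with a polynomial approximation factor reduce to \PLS? Together with
Corollary~\ref{cor:sivp}, this would give hardness for $\PPAD\cap\PLS$ under the
same assumption.

\newpage
\appendix

\section{The Full Reductions and Proofs for Section~\ref{sec:rc}}
\label{app:rc}

\subsection{\RC to \SOL}

We first define a directed multigraph. Its nodes are the cells
$(i,j)\in[I]\times[J]$, together with border nodes $(i,J+1)$ for $i\in[I]$ and
$(I+1,j)$ for $j\in[J]$. For each cell $(i,j)$ there are two \emph{links}:
\begin{itemize}
\item a link from $(i,j)$ to $(i,j+1)$, with value $R(i,j)$;
\item a link from $(i+1,j)$ to $(i,j)$, with value $C(i,j)$.
\end{itemize}
A link with value $w$ stands for $|w|$ parallel \emph{arcs}, numbered
$1,\dots,|w|$. They point along the link if $w>0$, and against it if $w<0$. The
\emph{surplus} of a node is its out-degree minus its in-degree.

\begin{lemma}
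\label{lem:surplus}
Every node with negative surplus gives a solution of \RC.
\end{lemma}
\begin{proof}
The surplus of a node is the total value of the links leaving it, minus the
total value of the links entering it. At $(i,J+1)$ this is $-R(i,J)$, and at
$(I+1,j)$ it is $C(I,j)$. At a cell $(i,j)$ it is
\[
\big(R(i,j)-R(i,j-1)\big)-\big(C(i,j)-C(i-1,j)\big),
\]
where the convention $R(i,0)=C(0,j)=0$ accounts for the missing links when $j=1$
or $i=1$. So the three kinds of node give solutions of types (R1), (R2), and
(R3), respectively.
\end{proof}

The vertices of our \SOL instance are the arcs, together with one extra start
vertex. Each node meets at most four links. We list its incoming arcs, first by
link and then by number, and we list its outgoing arcs in the same way. The
successor of the $s$th incoming arc is the $s$th outgoing arc, if that exists.
This map and its inverse can be computed from the values of the four links.

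Since $C(I,1)>0$, the node $(I+1,1)$ has outgoing arcs and no incoming arcs. Its
first outgoing arc therefore has no predecessor so far, and we make it the
successor of the start vertex. Observation~\ref{obs:graph} now applies. A vertex
without a successor is an arc whose head has negative surplus, and so it gives a
solution by Lemma~\ref{lem:surplus}.

\subsection{\SOL to \RC}

Let $(S,P)$ be an instance of \SOL. We may assume that $P(S(0^\ell))=0^\ell$,
since otherwise $0^\ell$ is a solution. Let $E(u,v)=1$ if $u\ne v$, $S(u)=v$,
and $P(v)=u$, and let $E(u,v)=0$ otherwise. Write
$\mathrm{in}(v)=\sum_uE(u,v)$ and $\mathrm{out}(u)=\sum_vE(u,v)$, both of which
lie in $\{0,1\}$. Index rows and columns by strings, with $0^\ell$ first, and set
\[
W(v,u)=E(u,v)-\mathbf 1[u=v]\cdot\mathrm{in}(v).
\]
Row $v$ is zero outside columns $P(v)$ and $v$, and column $u$ is zero outside
rows $S(u)$ and $u$. So the exact prefix sums $R$ and $C$ of $W$ are easy to
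compute, and there are no (R3) solutions. Every row sums to zero, so there are
no (R1) solutions.

Column $u$ sums to $\mathrm{out}(u)-\mathrm{in}(u)$, which is $1$ for the first
column. An (R2) solution $u$ has $\mathrm{out}(u)=0$ and $\mathrm{in}(u)=1$. If
$S(u)\ne u$, then the former gives $P(S(u))\ne u$. If $S(u)=u$, then the latter
gives $P(S(u))=P(u)\ne u$. In both cases $u$ is an (E1) solution. This completes
the proof of Theorem~\ref{thm:rc}.

\subsection{Proof of Lemma~\ref{lem:round}}
\label{app:round}

Let $K=3IJ+1$, which has polynomially many bits. By approximating to within
$1/4$ and then rounding, we can compute integers $\tilde R(i,j)$ and
$\tilde C(i,j)$ in polynomial time such that
\[
\Big|\tilde R(i,j)-K\sum_{j'\le j}W(i,j')\Big|<1
\quad\text{and}\quad
\Big|\tilde C(i,j)-K\sum_{i'\le i}W(i',j)\Big|<1 .
\]
Set $\tilde R(i,0)=\tilde C(0,j)=0$. The differences
$\tilde R(i,j)-\tilde R(i,j-1)$ and $\tilde C(i,j)-\tilde C(i-1,j)$ are both
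integers at distance less than $2$ from $KW(i,j)$. Hence
\begin{equation}
\label{eq:err}
\big(\tilde R(i,j)-\tilde R(i,j-1)\big)-\big(\tilde C(i,j)-\tilde C(i-1,j)\big)\ge-3 .
\end{equation}
For $(i,j)\in[I]\times[J]$ we define
\[
R(i,j)=\tilde R(i,j)-3(J-j),\qquad
C(i,j)=\tilde C(i,j)-3Ji\cdot\mathbf 1[j=1].
\]
The first column of $W$ sums to at least $1$, so the integer $\tilde C(I,1)$ is
at least $K$. Thus $C(I,1)\ge1$, and we have a valid instance of \RC. We consider
the three types of solution.

\begin{itemize}
\item For $j\ge2$, replacing $\tilde R,\tilde C$ by $R,C$ increases the left side
of~\eqref{eq:err} by $3$. For $j=1$ it increases it by $-3(J-1)+3J=3$. So there
are no (R3) solutions.
\item For $j\ge2$, the integer $C(I,j)=\tilde C(I,j)$ is greater than $-1$,
because column $j$ of $W$ has a non-negative sum. So there are no (R2) solutions.
\item The row sums of $W$ are integers, so $R(i,J)=\tilde R(i,J)$ is exactly $K$
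times the sum of row $i$. An (R1) solution is therefore a row with a positive
sum, which yields a solution of the original instance. \qed
\end{itemize}

\section{The Full Reduction and Proofs for Section~\ref{sec:mink}}
\label{app:mink}

\subsection{Exponential sums over boxes}

We order the points of a box lexicographically. The position of a point in this
order, and the point in a given position, are computed by mixed-radix conversion.

\begin{lemma}
\label{lem:box}
Given a box $Y=\prod_{l=1}^s\{0,\dots,c_l-1\}$, a point $u\in Y$, and a vector
$\theta\in\mathbb Q^s$, we can approximate
$\sum_{v\in Y,\,v\le u}e(\theta\cdot v)$ to within $2^{-b}$ in time polynomial in
$b$ and the size of the input.
\end{lemma}
\begin{proof}
Let $g(\vartheta,c)=\sum_{v=0}^{c-1}e(\vartheta v)$. Grouping the points $v<u$ by
the first coordinate in which they differ from $u$ shows that the sum equals
\[
e(\theta\cdot u)+\sum_{l=1}^s\Big(\prod_{l'<l}e(\theta_{l'}u_{l'})\Big)\cdot
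g(\theta_l,u_l)\cdot\Big(\prod_{l'>l}g(\theta_{l'},c_{l'})\Big).
\]
Each product has $s$ factors, and the $l$th has modulus at most $c_l$. If every
factor is known to within $\eta\le1$, then the product is known to within
$s\eta\prod_l(c_l+1)$. So polynomially many bits of each factor suffice.

If $\vartheta$ is an integer, then $g(\vartheta,c)=c$. Otherwise
$g(\vartheta,c)=(e(c\vartheta)-1)/(e(\vartheta)-1)$. If $\vartheta$ has
denominator $D$, then $|e(\vartheta)-1|=2|\sin\pi\vartheta|\ge4/D$, so the
division loses only $O(\log D)$ bits. Finally, we can evaluate $e$ at a rational
point to any polynomial number of bits, by reducing modulo $1$ and using the
Taylor series.
\end{proof}

\subsection{\BC to \RC}

We view both $X\times X$ and $G$ as boxes, and order the rows and columns of the
matrix~\eqref{eq:W} accordingly. The first column is then $t=0$. We check the
three conditions of Lemma~\ref{lem:round}.

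\head{Prefix sums.}
Fix a row $(x,y)$, and let $g=h(x)-h(y)$. As a function of $t$, we have
$\chi_t(g)=e(\theta\cdot t)$ with $\theta_l=g_l/q_l$. So a non-empty prefix sum
of the row is the real part of a sum covered by Lemma~\ref{lem:box}, minus
$|G|\cdot\mathbf 1[x=y]$.

Now fix a column $t$, and let $\theta_j=\sum_lt_l(a_j)_l/q_l$. Then
$\chi_t(h(x)-h(y))=e(\theta\cdot x-\theta\cdot y)$, so Lemma~\ref{lem:box}
applies to the box $X\times X$ with the vector $(\theta,-\theta)$. When $t=0$ we
must also subtract $|G|$ times the number of pairs $(x',x')\le(x,y)$. This number
is $|\{x'\in X:x'<x\}|+\mathbf 1[x\le y]$, which we can compute exactly.

\head{Row sums.}
We have $\sum_{t\in G}\chi_t(g)=|G|\cdot\mathbf 1[g=0]$. So row $(x,y)$ sums to
$|G|$ if $x\ne y$ and $h(x)=h(y)$, and it sums to zero in all other cases. A row
with a positive sum is therefore a solution of \BC.

\head{Column sums.}
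Since $\chi_t(h(x)-h(y))=\chi_t(h(x))\overline{\chi_t(h(y))}$, column $t$ sums to
\[
\Big|\sum_{x\in X}\chi_t(h(x))\Big|^2-|G|\,|X|\cdot\mathbf 1[t=0].
\]
This is non-negative when $t\ne0$. When $t=0$ it equals $|X|(|X|-|G|)\ge1$.

\medskip
By Lemma~\ref{lem:round} and Theorem~\ref{thm:rc}, it follows that \BC is in
\PPADS.

\subsection{Completing the proof of Theorem~\ref{thm:ppads}}
\label{app:four}

It remains to reduce the four problems to \BC.

\head{\ES.}
Take $G=\Z_{2^m-1}$ and $X=\{0,1\}^m$. Every subset sum lies in
$\{0,\dots,2^m-2\}$, so two sums that agree in $G$ are equal.

\head{\SIS.}
Take $G=\Z_q^n$ and $X=\{0,\dots,\beta\}^m$, and let the $a_j$ be the columns of
$A$. A collision gives the solution $z=x-y$.

\head{\Mink.}
If $B$ is singular, then any non-zero integer vector in its kernel is a solution.
Otherwise we scale $B$ to be an integer matrix, which does not change the set of
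solutions, and we put $D=|\det B|$. In polynomial time we can find unimodular
$U,V$ such that $UBV$ is diagonal with positive entries
$q_1,\dots,q_n$~\cite{KB79}. Let $G=\prod_l\Z_{q_l}$, so that $|G|=D$, and let
$a_j$ be the image in $G$ of the $j$th column of $U$. A vector $v\in\Z^n$ lies in
$B\Z^n$ if and only if $\sum_jv_ja_j=0$ in $G$.

Take $X=\{0,\dots,\lfloor D^{1/n}\rfloor\}^n$, which has more than $D$ points. A
collision gives a non-zero $v=x-y\in B\Z^n$ with $\|v\|_\infty\le D^{1/n}$, and
we output $z=B^{-1}v$.

\head{\Dir.}
Let $c$ be a common denominator of the $\alpha_i$. Take $G=\Z_{Nc}^n$ and
$X=\{0,\dots,N^n\}\times\{0,\dots,c-1\}^n$, so that $|X|>|G|$. The first group
element is $(Nc\alpha_1,\dots,Nc\alpha_n)$, and the others are the unit vectors.
A collision gives a non-zero integer vector $(d,s_1,\dots,s_n)$ with
$|d|\le N^n$ and $|s_i|<c$, and integers $p_i$ with $Nc\alpha_id+s_i=Ncp_i$. Thus
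$|d\alpha_i-p_i|<1/N$. If $d=0$, then $Nc$ divides every $s_i$, which forces
$s=0$ and is impossible. So, after changing all signs if necessary, we have a
solution. \qed

\section{The Full Reduction and Proofs for Section~\ref{sec:sis}}
\label{app:sis}

Fix an instance of \ZS with $q=p^k$, and let $r=kn$. Throughout, $x$ ranges over
$\{0,1\}^m$, and $Ax$ is taken modulo $q$. We will define sets whose elements
have a sign $\sigma\in\{+1,-1\}$. A \emph{pairing} on such a set is a
polynomial-time involution, defined on a polynomial-time recognizable subset,
that reverses the sign. All of our sets can be recognized in polynomial time, and
their elements have polynomial length.

\subsection{Two pairings from characters}

Let $F$ be the set of pairs $(x,t)\in\{0,1\}^m\times\Z_q^n$ with
$\ip{t}{Ax}\in\{0,q/p\}$, and let
\[
\sigma(x,t)=\begin{cases}
(-1)^{|x|}&\text{if }\ip{t}{Ax}=0,\\
-(-1)^{|x|}&\text{if }\ip{t}{Ax}=q/p.
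\end{cases}
\]
The subset $F_0=\{(0,t):t\in\Z_q^n\}$ has $p^r$ elements, all with sign $+1$.

\begin{lemma}
\label{lem:phi}
There is a pairing $\phi$ on $F$ that is defined at $(x,t)$ whenever $t$ is not a
(Z2) solution.
\end{lemma}
\begin{proof}
Let $j$ be the least index with $\ip{t}{a_j}=0$, and flip the bit $x_j$. This
preserves $\ip{t}{Ax}$ and changes the parity of $|x|$. Since $j$ depends only on
$t$, the map is an involution.
\end{proof}

\begin{lemma}
\label{lem:psi}
There is a pairing $\psi$ on $F\setminus F_0$ that is defined at $(x,t)$ whenever
$x$ is not a (Z1) solution.
\end{lemma}
\begin{proof}
Here $x\ne0$, so if $x$ is not a (Z1) solution then $g=Ax$ is non-zero. Let $g_l$
be its first non-zero coordinate, and write $g_l=p^vw$ with $v<k$ and $p\nmid w$.
Let $u\in\Z_q^n$ have $u_l=p^{k-1-v}w^{-1}$ and zeros elsewhere, so that
$\ip{u}{g}=q/p$. We set $\psi(x,t)=(x,t+u)$ if $\ip{t}{g}=0$, and
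$\psi(x,t)=(x,t-u)$ if $\ip{t}{g}=q/p$. This exchanges the two cases in the
definition of $\sigma$. Since $u$ depends only on $x$, the map is an involution.
\end{proof}

\subsection{A pairing from binomial coefficients}

Represent the entries of $A$ by integers in $\{0,\dots,q-1\}$. For $i\in[n]$ let
\[
U_i(x)=\{(0,c):1\le c\le q-1\}\ \cup\ \{(j,c):j\in[m],\ x_j=1,\ 1\le c\le A_{ij}\}.
\]
This set has $s_i(x)+q-1$ elements, where $s_i(x)=\sum_jA_{ij}x_j$ is computed
over the integers. Let $O$ be the set of tuples $o=(x,T_1,\dots,T_n)$ in which
each $T_i$ is a subset of $U_i(x)$ of size $q-1$, and let $\sigma(o)=(-1)^{|x|}$.
The number of tuples with a given $x$ is
\[
N(x)=\prod_{i=1}^n\binom{s_i(x)+q-1}{q-1}.
\]
In particular there is exactly one tuple with $x=0$. We call it $o_0$, and note
that $\sigma(o_0)=+1$. Let $O'$ be the set of tuples with $Ax\ne0$. Every tuple
outside $\{o_0\}\cup O'$ contains a (Z1) solution.

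\begin{lemma}
\label{lem:tau}
There is a pairing $\tau$ that is defined on all of $O$.
\end{lemma}
\begin{proof}
The sets $T_i$ have $n(q-1)<m$ elements in total. So there is a least $j\in[m]$
such that no $T_i$ contains a pair of the form $(j,c)$. We flip $x_j$ and keep
the sets $T_i$. Flipping $x_j$ only adds or removes pairs of the form $(j,c)$ in
$U_i(x)$, so the result lies in $O$, and it has the opposite sign. Since $j$
depends only on $T_1,\dots,T_n$, the map is an involution.
\end{proof}

\begin{lemma}
\label{lem:digits}
There is a signed set $H$, and a bijection $O'\to H\times\{0,\dots,p-1\}$, such
that the bijection and its inverse run in polynomial time, and each $o\in O'$ has
the same sign as the first component of its image.
\end{lemma}
\begin{proof}
In base $p$, the number $q-1$ consists of $k$ digits equal to $p-1$. By Lucas'
theorem, $\binom{s+q-1}{q-1}$ is therefore divisible by $p$ unless the last $k$
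digits of $s+q-1$ all equal $p-1$, that is, unless $q\mid s$. Hence $p\mid N(x)$
whenever $Ax\ne0$. We let
\[
H=\{(x,c):Ax\ne0,\ 0\le c<N(x)/p\},\qquad\sigma(x,c)=(-1)^{|x|}.
\]

Given $x$, number the elements of $U_i(x)$ from zero in lexicographic order. A
subset with numbers $c_1<\dots<c_{q-1}$ has rank $\sum_l\binom{c_l}{l}$ in the
combinatorial number system, and it can be recovered greedily from its rank. This
takes polynomial time because $|U_i(x)|\le(m+1)q$. Combining the $n$ ranks in
mixed radix gives a bijection from the tuples with this $x$ to
$\{0,\dots,N(x)-1\}$. If the result for $o$ is $pc+d$ with $0\le d<p$, then we
map $o$ to $((x,c),d)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zs}}

We now build the graph that corresponds to~\eqref{eq:series}.

\head{Vertices.}
A \emph{word} is a sequence $w=(o_1,\dots,o_i)$ of elements of $O'$ with
$0\le i\le r$. A \emph{top vertex} is a pair $(\eta,f)$ with
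$\eta=(\eta_1,\dots,\eta_r)\in H^r$ and $f\in F$. Their signs are
\[
\sgn(w)=\prod_{l=1}^i\big(-\sigma(o_l)\big),\qquad
\sgn(\eta,f)=\sigma(f)\prod_{l=1}^r\big(-\sigma(\eta_l)\big).
\]
By Lemma~\ref{lem:digits}, a word of length $r$ is the same as a sequence
$\eta\in H^r$ together with $r=kn$ digits in base $p$. Reading these digits in
$n$ groups of $k$ gives a vector $t\in\Z_q^n$, and we identify the word with the
top vertex $(\eta,(0,t))$. This is a polynomial-time bijection between the words
of length $r$ and $H^r\times F_0$. It preserves $\sgn$, because $\sigma=+1$ on
$F_0$. The vertices of our graph are the words and the top vertices, subject to
this identification. They have polynomial length.

\head{Edges.}
Every vertex $v$ has an \emph{upper port} with sign $\sgn(v)$. Every vertex $v$
other than the empty word also has a \emph{lower port} with sign $-\sgn(v)$. We
join ports by the following rules.
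\begin{enumerate}
\item Let $w$ be a word of length less than $r$. Write $[w,o_0]$ for the upper
port of $w$, and for $o\in O'$ write $[w,o]$ for the lower port of the extended
word $wo$. For each $o\in\{o_0\}\cup O'$, we join $[w,o]$ to $[w,\tau(o)]$,
provided that $\tau(o)\in\{o_0\}\cup O'$.
\item We join the upper port of a top vertex $(\eta,f)$ to the upper port of
$(\eta,\phi(f))$, provided that $\phi(f)$ is defined.
\item If $f\notin F_0$, then we join the lower port of $(\eta,f)$ to the lower
port of $(\eta,\psi(f))$, provided that $\psi(f)$ is defined.
\end{enumerate}
A port that is not joined to another is \emph{free}.

\begin{lemma}
\label{lem:ports}
Each port is joined to at most one other port, which can be found in polynomial
time. Joined ports have opposite signs and belong to different vertices. A free
port yields a solution of \ZS in polynomial time.
\end{lemma}
\begin{proof}
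Rule~1 covers the upper ports of words of length less than $r$, and the lower
ports of non-empty words. Rule~2 covers the upper ports of top vertices,
including words of length $r$. Rule~3 covers the lower ports of top vertices that
are not words. So each port falls under exactly one rule, and in Rule~1 it has a
unique name $[w,o]$. Since $\tau$, $\phi$, and $\psi$ are polynomial-time
involutions, the first claim follows.

The port $[w,o]$ has sign $\sgn(w)\sigma(o)$. For $o=o_0$ this holds because
$\sigma(o_0)=+1$, and for $o\in O'$ it holds because
$-\sgn(wo)=\sgn(w)\sigma(o)$. As $\tau$ reverses $\sigma$, Rule~1 joins ports of
opposite signs. In Rules~2 and~3 the sequence $\eta$ is fixed and $\sigma(f)$ is
reversed, so the same is true there. A pairing has no fixed points, and within
each rule different values of $o$ or $f$ give different vertices. This proves the
second claim.

If $[w,o]$ is free, then $\tau(o)$ lies outside $\{o_0\}\cup O'$, and so it
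contains a (Z1) solution. If a port covered by Rule~2 is free, then $f$ contains
a (Z2) solution by Lemma~\ref{lem:phi}. If a port covered by Rule~3 is free, then
$f$ contains a (Z1) solution by Lemma~\ref{lem:psi}.
\end{proof}

\head{Completing the proof.}
We direct each edge from its positive port to its negative port. The empty word
has a single port, which is positive. If that port is free, then
Lemma~\ref{lem:ports} already gives a solution, and the reduction outputs a fixed
instance of \EOL. Otherwise the empty word has a successor and no predecessor,
and we take it as the start vertex.

Every other vertex has one positive port and one negative port. So all in-degrees
and out-degrees are at most one, and Observation~\ref{obs:graph} gives an
instance of \EOL. Any solution of that instance is a vertex, other than the empty
word, that lacks a successor or a predecessor. Such a vertex has a free port, and
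it yields a solution of \ZS by Lemma~\ref{lem:ports}. \qed

\subsection{Proofs of Theorem~\ref{thm:sis} and Corollary~\ref{cor:sivp}}
\label{app:pairs}

\begin{proof}[Proof of Theorem~\ref{thm:sis}]
Let $M=3qn\lceil\log_2q\rceil$, so that $M>n(q-1)$ and $m\ge2M+2q$. For
$l=1,\dots,M$, choose an ordered pair $(u_l,v_l)$ of distinct indices uniformly
from those in $[m]$ that have not been used yet. Let $A'\in\Z_q^{n\times M}$ have
columns $a_{u_l}-a_{v_l}$. Then $A'$ is an instance of \ZS, and we apply
Theorem~\ref{thm:zs} to it.

Fix $t\in\Z_q^n$, and give index $j$ the colour $\ip{t}{a_j}\in\Z_q$. Before each
choice there are $m'\ge2q$ unused indices. If $n_c$ of them have colour $c$, then
by the Cauchy--Schwarz inequality the next pair is monochromatic with probability
\[
\frac{\sum_cn_c^2-m'}{m'(m'-1)}\ \ge\ \frac{m'/q-1}{m'-1}\ \ge\ \frac1q-\frac1{m'}
\ \ge\ \frac1{2q},
\]
whatever the earlier choices were. The vector $t$ is a (Z2) solution for $A'$
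only if no pair is monochromatic, which has probability at most
$\exp(-M/(2q))\le q^{-2n}$. By a union bound over $t$, with probability at least
$1-q^{-n}$ there are no (Z2) solutions.

In that case every solution of the \EOL instance yields a non-zero
$x\in\{0,1\}^M$ with $A'x=0$. We set $z_{u_l}=x_l$ and $z_{v_l}=-x_l$, and we set
the remaining coordinates to zero. The pairs are disjoint, so $z$ is a non-zero
vector in $\{-1,0,1\}^m$, and $Az=A'x=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sivp}]
Let $q$ be the least power of two that is at least $\max(2,n^{1+\eps})$, and let
$m=8qn\log_2q$. To sample from $\mathcal D_n$, choose $A\in\Z_q^{n\times m}$
uniformly and apply Theorem~\ref{thm:sis}. An algorithm that solves the resulting
instance with probability $\rho$ finds, with probability at least $\rho-q^{-n}$,
a non-zero $z\in\{-1,0,1\}^m$ with $Az\equiv0$.

Any such $z$ has $\|z\|_2\le L$, where $L=\sqrt m=\tilde O(n^{1+\eps/2})$. For
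all large $n$ we have $q\ge L\cdot n^{\eps/3}$. So Theorem~\ref{thm:mp} applies
with $\delta=\eps/3$, and it gives the factor
$\gamma=\tilde O(n^{3/2+\eps/2})$, which is at most $n^{3/2+\eps}$ for large $n$.
The last statement of the corollary follows because finding a Nash equilibrium of
a two-player game is \PPAD-complete~\cite{CDT09}.
\end{proof}

\end{document}
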